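\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmintr}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\WW}{\mathcal W}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}

\begin{document}

\title[Stein fillings of unit cotangent bundles]
{Stein fillings of unit cotangent bundles\\ of simply connected manifolds}
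\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $Q$ be a closed simply connected manifold of dimension at least three.
We prove that every Stein filling of the unit cotangent bundle of $Q$ has
the integral homology of $Q$. If the Euler characteristic of $Q$ vanishes,
for instance if the dimension is odd, the filling is diffeomorphic to the
unit disc bundle.
\end{abstract}

\subjclass[2020]{57R17; 53D35, 53D37, 32Q28, 16E40}

\maketitle


\section{Introduction\label{sec:intro}}

The boundary of a Stein domain carries a natural contact structure, and the
domain is called a {\bf Stein filling} of this contact manifold. How much
of the domain is determined by its boundary? The unit cotangent bundle
$ST^*Q$ of a closed manifold $Q$ is filled by the unit disc bundle $DT^*Q$,
and one asks whether there is any other filling.

In higher dimensions, uniqueness theorems begin with the result of
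Eliashberg--Floer--McDuff on the standard sphere \cite{mcd91}, extended to
subcritically fillable manifolds in \cite{bgz19}. For unit cotangent
bundles the diffeomorphism type of fillings is known for a short list of
bases. It contains tori \cite{bgm22,gkz23} and products of $T^2$ with
unitary groups and spheres \cite{gkz23}. Odd-dimensional spheres were
settled by Bimmermann--Stratmann--Zehmisch \cite{bsz25}, after work of
Kwon--Zehmisch \cite{kz19} and Kwon--Oba \cite{ko26}, and real projective
spaces recently by Zhou \cite{zhou26}. Each of these proofs starts from an
explicit family of holomorphic curves special to the base. The closest
general result is also due to Zhou \cite[Theorem~D]{zhou21}. It implies that
Stein fillings have the rational cohomology of $Q$ if $Q$ is simply
connected, $\dim Q\geq4$ and $\pi_2Q\neq0$. The last condition is needed to
kill symplectic cohomology by a local system, as in \cite{rit09,afo17}.
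Here we treat all simply connected bases.

Equip $M=ST^*Q$ with its canonical contact structure $\xi$ and write
$W_0=DT^*Q$ for the {\bf standard filling}.

\begin{thmintr}
\label{thm:main}
Let $Q$ be a closed simply connected manifold of dimension $n\geq3$, and let
$W$ be a Stein filling of $(M,\xi)$.
\begin{enumerate}
\item[(a)] $W$ is simply connected, $H_*(W;\Z)\cong H_*(Q;\Z)$, and a
generator of $H_n(W;\Z)$ has self-intersection $\pm\chi(Q)$.
\item[(b)] If $\chi(Q)=0$, in particular if $n$ is odd, then $W$ is
diffeomorphic to $W_0$.
\end{enumerate}
\end{thmintr}

Part (b) applies, for example, to all compact simply connected Lie groups.
Most of the results quoted above allow Liouville or symplectically
aspherical fillings, whereas our proof needs the Stein hypothesis. For
$\chi(Q)\neq0$ we do not determine the diffeomorphism type.

The main task is to compute $\chi(W)$. The partially wrapped Fukaya
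categories of $W$ and $W_0$, for a common stop, share the subcategory
generated by the linking discs. A rational cohomology class of lowest
positive degree acts on them by a derivation. Modulo a large prime $p$ the
derivation comes from an action of a finite group scheme. We show that this
action is free, in a homological sense, on both wrapped categories. As in
Smith theory, the Euler characteristics then agree modulo $p$. The
difficulty is that the action which $W$ induces on the shared subcategory is
known to be standard only to first order. Proposition~\ref{prop:extend}
overcomes this. Twisting by higher homotopy groups appears, for $T^*Q$
itself, in \cite{bdho24}. We also borrow ideas from crepant categorical
resolutions \cite{kuz08}, Rabinowitz Fukaya categories \cite{ggv22}, Tate
cohomology \cite{buch21} and hopfological algebra \cite{qi14}.


\section{From Euler characteristic to diffeomorphism type\label{sec:red}}

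For $n=3$ the manifold $Q$ is $S^3$ by Perelman's theorem, and
Theorem~\ref{thm:main} is contained in \cite{bsz25}. From now on $n\geq4$.
We regard $W$ as a Weinstein domain.


\subsection{Characterisation via homology\label{subsec:top}}

The handles of $W$ have index at most $n$. So $H_nW$ is free, $H_jW=0$ for
$j>n$, and the pair $(W,M)$ is $(n-1)$-connected. Hence $\pi_1W=1$ and
\[
H^j(W)\cong H^j(M)\cong H^j(Q)\,,\qquad j\leq n-2\,,
\]
with any coefficients, and likewise in homology. In particular $c_1(W)=0$.
By the Gysin sequence $H_{n-1}M\cong\Z/\chi(Q)$ is generated by a fibre, and
we have an exact sequence
\begin{equation}
\label{eq:pair}
H_nM\ra H_nW\ra H_n(W,M)\ra\Z/\chi(Q)\ra H_{n-1}W\ra0\,.
\end{equation}

\begin{lem}
\label{lem:top}
For a prime $p$ we have $H_{n-1}(W;\F_p)=0$, except possibly if $n$ is odd
and $Q$ is an $\F_p$-homology sphere. If $H_{n-1}(W;\F_p)=0$ for all $p$ and
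$\chi(W)=\chi(Q)$, then Theorem~\ref{thm:main} holds for $W$.
\end{lem}

\begin{proof}
If $Q$ is not an $\F_p$-homology sphere, the generator of $H^n(Q;\F_p)$ is a
product of two classes of degree at most $n-2$. Its pull-back to $M$, which
is dual to the fibre, therefore extends over $W$. So the fibre bounds in
$W$ modulo $p$. If $Q$ is an $\F_p$-homology sphere and $n$ is even, then
$\chi(Q)=2$. Were $H_{n-1}W\neq0$, the free group $H_nW$ would map onto
$H_n(W,M)\cong H^nW$ by \eqref{eq:pair}. This group has the same rank and
non-zero torsion, which is impossible.

Under the hypotheses of the second claim $H_{n-1}W=0$ and $H_nW\cong\Z$, so
(a) follows from \eqref{eq:pair}. If $\chi(Q)=0$, let $s$ be a section of
$M\ra Q$. Then $s_*[Q]$ generates $H_nM$, which maps onto $H_nW$. Thus
$s\colon Q\ra W$ is a homotopy equivalence. Push $s(Q)$ into the interior of
$W$, where it has normal bundle $T^*Q$. As in \cite{kz19}, the complement of
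a tubular neighbourhood is a simply connected $h$-cobordism, and (b)
follows.
\end{proof}

\begin{rem}
If $\pi_1Q$ is finite and $\chi(Q)=0$, Theorem~\ref{thm:main} applies to the
universal cover of $W$. So $s$ is again a homotopy equivalence, and $W$ is
diffeomorphic to $W_0$ provided the Whitehead group of $\pi_1Q$ vanishes.
\end{rem}


\subsection{Symplectic cohomology and reduction\label{subsec:sh}}

Take the contact form of a bumpy metric on $Q$. The Conley--Zehnder index of
a closed Reeb orbit $\gamma$ is the Morse index of a geodesic, so
\begin{equation}
\label{eq:index}
\mu_{\mathrm{CZ}}(\gamma)+n-3\geq n-3>0\,.
\end{equation}
Hence positive symplectic cohomology $SH_+^*$ is the same for $W$ and $W_0$
\cite{co18,zhou21}.

Suppose $Q$ is not spin. Then the local system in Viterbo's isomorphism
\cite{abo15} is non-trivial on the based loop space, and
$SH^*(W_0;\F_p)=0$ for odd $p$ by the argument of \cite{afo17}. By
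\cite[Corollary~B]{zhou21} this forces $H^*(W;\F_p)\cong H^*(Q;\F_p)$. As
$Q$ is not an $\F_2$-homology sphere, Lemma~\ref{lem:top} applies. So we
assume that $Q$ is spin. Then
\begin{equation}
\label{eq:shplus}
SH^j_+(W)\cong H_{n-j}(\mathcal LQ,Q)\,,
\end{equation}
where $\mathcal LQ$ is the free loop space. In particular $SH^j(W)=0$ for
$j>n$.

If $H^2(Q;\Q)\neq0$, then $\chi(W)=\chi(Q)$ by \cite[Theorem~D]{zhou21}.
Homology spheres are dealt with in Proposition~\ref{prop:spheres}. There
remains the {\bf main case}: the least $k>0$ with $H^k(Q;\Q)\neq0$ satisfies
$3\leq k\leq n/2$. In this case we have to prove $\chi(W)=\chi(Q)$.


\subsection{Stopping at a page\label{subsec:stop}}

We work over $\F=\F_p$. Categories are idempotent complete and
$\Z$-graded, and tensor products and $\Hom$ are derived. For a dg algebra
$E$ we write $E^e=E\otimes E^{\mathrm{op}}$, $E^!=\Hom_{E^e}(E,E^e)$, and
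$E^\vee$ for the linear dual. The Hochschild complexes are $CC^*$ and
$CC_*$.

After a Weinstein homotopy, $W$ is the total space of a Lefschetz fibration
with Weinstein fibre \cite{gp17}. Take a page of the induced open book on
$M$ as a stop, both for $W$ and for $W_0$. Let $\XX$ and $\XX_0$ be the
partially wrapped Fukaya categories. Let $\DD\subset\XX$ be the thick
subcategory generated by the sum $G$ of the linking discs. Write
$\XX=\Perf E$ with $G=eE$ for an idempotent $e$, and put
\[
B=eEe\,,\qquad\Phi=Ee\otimes_BeE\,,\qquad
\WW=\mathrm{cone}(\Phi\ra E)\,.
\]
Thus $\WW$ is the dg algebra that represents $\XX/\DD$. The subscript $0$
denotes the same objects for $W_0$. We use the following known results.

\begin{enumerate}
\item[(F1)] $\XX$ has a full exceptional collection of thimbles, and $\XX_0$
is generated by the linking discs and a cotangent fibre $F$. Both
categories are smooth \cite[Section~1]{gps24}. Both are proper, because the
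complement of a page is a contactisation
\cite[Example~2.18, Lemma~3.44]{gps20}.
\item[(F2)] $\Perf\WW$ is the wrapped Fukaya category of $W$
\cite[Section~1]{gps24}.
\item[(F3)] The Orlov functor from the wrapped category of the page, whose
image generates $\DD$, is spherical \cite[Theorem~1.3]{syl19}. So its left
and right adjoints differ by an autoequivalence.
\item[(F4)] $\WW^!\simeq\WW[-n]$, and
$HH_j(\WW)\cong SH^{n-j}(W)\cong HH^{n-j}(\WW)$ \cite{gan13,cdgg24}.
\item[(F5)] The algebra $A=\End_{\WW_0}(F)$ is $C_{-*}(\Omega Q)$, and the
zero section is the augmentation module $\F$ \cite{abo11}.
\end{enumerate}
Statements (F2)--(F4) hold for $W_0$ as well, and so does the next lemma.

\begin{lem}
\label{lem:dual}
\begin{enumerate}
\item[(a)] $\Hom_E(\WW,E)\simeq\WW^\vee[-n]$.
\item[(b)] The fibre $J$ of the restriction $CC^*(E)\ra CC^*(B)$ has
$H^jJ\cong HH_{j-n}(\WW)^\vee$. In particular $H^jJ=0$ for $j<n$.
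\item[(c)] Restriction identifies $CC^*(E,\Phi)\ra CC^*(B)$ with the
evaluation map $B^!\otimes_{B^e}B\ra CC^*(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
The right adjoint of the Orlov functor kills the $E$-module $\WW$. By (F3)
so does the left adjoint. Thus
$0=\Hom_E(\WW,eE)=(\WW\otimes_EE^\vee e)^\vee$. The opposite categories give
$eE^\vee\otimes_E\WW=0$. So $\WW\otimes_EE^\vee$ and $E^\vee\otimes_E\WW$
are one and the same $\WW$-bimodule. As $E^!$ is inverse to $E^\vee$, this
bimodule is inverse to $\WW\otimes_EE^!\otimes_E\WW=\WW^!$. By (F4),
\begin{equation}
\label{eq:serre}
\WW\otimes_EE^\vee\simeq\WW[n]\,.
\end{equation}
Dualising gives (a). Since $CC^*(B)=\Hom_{E^e}(\Phi,E)$, we have
$J=\Hom_{E^e}(\WW,E)=(\WW\otimes_{E^e}E^\vee)^\vee$, which gives (b). In the
same way $\Hom_{E^e}(\WW,Ee\otimes eE)=0$, so that
$CC^*(E,Ee\otimes eE)\simeq B^!$. By smoothness $CC^*(E,-)$ commutes with
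colimits. As $\Phi=(Ee\otimes eE)\otimes_{B^e}B$, claim (c) follows.
\end{proof}


\subsection{Bulk classes\label{subsec:bulk}}

A closed derivation $\partial$ of degree $k-1$ of a dg algebra defines a
class in $HH^k$. This class vanishes on a cofibrant module $X$ if and only
if $X$ has a {\bf connection}, i.e.\ a closed operator $\nabla$ that
satisfies the Leibniz rule with respect to $\partial$. Then $[\nabla,-]$ is
a derivation of $\End(X)$, which we also call $\partial$. Conversely, a
Hochschild class that vanishes on a generator is represented by a derivation
of a cofibrant model of its endomorphism algebra.

The category $\XX$ is the localisation, at continuation elements, of a
directed $A_\infty$-category $\OO$. Its objects are Lagrangians together with
cofinal sequences of wrappings \cite{gps20}, and we only put discs into
$\OO$. Let $a\in H^k(W;\Z)$, $k\geq3$. A finite union of mutually transverse
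discs is homotopy equivalent to a graph. So $a$ lifts uniquely to a class
relative to this union, and is dual to a cycle $Z$ that misses the discs.
Counting polygons with one interior marked point on $Z$ gives a Hochschild
cocycle, without term of length zero, on the corresponding finite
subcategory. By the usual arguments \cite{sei08,sie16} this subcategory and
the Hochschild class are independent of all choices, up to
quasi-isomorphism. The reduced Hochschild complexes of finite directed
categories are finite-dimensional. So these classes determine a class on
$\OO$, which descends to
\[
\CO(a)\in HH^k(E)\,.
\]
It vanishes on each of the discs.

\begin{lem}
\label{lem:x}
Suppose $H^j(Q;\F)=0$ for $0<j<k$, and $a\in H^k(W_0;\Z)$ is non-zero modulo
$p$. Then the derivation of $A$ induced by $\CO(a)$ satisfies $\partial x=1$
for some $x\in H^{1-k}A$.
\end{lem}

\begin{proof}
Consider one-dimensional spaces of polygons with one side on the zero
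section and an interior marked point on $Z$. Apart from the usual breaking,
the marked point can run into that side. These ends are polygons with a
boundary point on $Z\cap Q$. So $\CO(a)$ acts on the zero section by
$a\in H^k(Q;\F)=\Ext^k_A(\F,\F)$. As $H^jA=0$ for $1-k<j<0$, this group is
$\Hom(H^{1-k}A,\F)$, and the class by which $\partial$ acts on $\F$ is the
functional $x\mapsto\partial x\in H^0A=\F$.
\end{proof}


\subsection{Linking discs and neck stretching\label{subsec:neck}}

\begin{lem}
\label{lem:neck}
There is an equivalence $\DD\simeq\DD_0$ that matches the linking discs.
Given $a\in H^k(W;\Z)=H^k(W_0;\Z)$ with $3\leq k\leq n/2$, it can be chosen
to match the restrictions of the two classes $\CO(a)$.
\end{lem}

\begin{proof}
The linking discs and their wrappings can be taken inside the
symplectisation $\R\times M$. Cofinality is a condition on the Legendrian
boundaries, so the same sequences serve for both fillings. Make the steps so
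short that each continuation element spans a one-dimensional Floer group.
Exhaust the two resulting directed categories by finite subcategories
$\OO_r$ and $\OO_{0,r}$ on the same objects.

Fix $r$, and let the Lagrangians lie in $(0,\infty)\times M$. There we use
the same generic domain-dependent almost complex structures and the same
cycle $Z$ for both fillings. On a neck $[-T,0]\times M$ we use a cylindrical
structure. Suppose that for $T\ra\infty$ some polygons in a moduli space of
dimension $m<n-3$ reach the lower end of the neck. Their energy is bounded,
so we can pass to a limit building \cite{behwz03}. Its top level is a
possibly broken polygon with at least one negative puncture. By exactness
there are no other top components, so each puncture is capped by a building
of the topological type of a plane. Since $c_1=0$ on both fillings,
\eqref{eq:index} shows that the top level lies in a moduli space of
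dimension at most $m-(n-3)<0$. This contradicts regularity. The operations
use $m=0$, and the cocycle uses $m=k-2<n-3$. Hence for large $T$ they agree
for $W$ and $W_0$.

Now fix Floer data for each filling once and for all, and pass to minimal
models. Let $I_r$ be the set of strictly unital $A_\infty$-isomorphisms
$\OO_r\ra\OO_{0,r}$ that fix the objects and match the Hochschild classes.
We have shown $I_r\neq\emptyset$. The set is finite, since $\F$ is finite
and the categories are directed. So $\varprojlim I_r\neq\emptyset$. An
element of the limit matches continuation elements up to scalars, and
therefore descends to the localisations.
\end{proof}

From now on we identify $\DD$ with $\DD_0$.


\subsection{Counting and reduction\label{subsec:count}}

Write $\chi(E)$ for the Euler characteristic of the finite-dimensional space
$HH_*(E)$.

\begin{lem}
\label{lem:count}
$\chi(W)-\chi(Q)=(-1)^n\big(\chi(E)-\chi(E_0)\big)$.
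\end{lem}

\begin{proof}
There is an exact triangle
\begin{equation}
\label{eq:triangle}
CC_*(B)\lra CC_*(E)\lra CC_*(\WW)\,.
\end{equation}
By (F4) and \eqref{eq:shplus} all three homologies are bounded below and of
finite type. Let $\chi_j$ be the alternating sum of dimensions in
homological degrees $\leq j$. For large $j$ the triangle gives
$\chi_j(HH_*\WW)=\chi(E)-\chi_{j-1}(HH_*B)$. The sequence that relates
$H^*(W)$, $SH^*(W)$ and $SH_+^*(W)$ gives
$\chi_j(HH_*\WW)=(-1)^n\chi(W)+\chi_j(H_*(\mathcal LQ,Q))$. Subtract the
same identities for $W_0$.
\end{proof}

We compare $\chi(E)$ and $\chi(E_0)$ in the next section.


\section{A free action\label{sec:action}}

Assume that we are in the main case. Fix $a\in H^k(Q;\Z)$ of infinite order,
and let $p$ be so large that Lemma~\ref{lem:x} applies. Consider the Hopf
algebra
\[
\Gamma=\F[\partial]/(\partial^\ell)\,,\qquad|\partial|=k-1\,,\qquad
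\ell=\begin{cases}2&\text{for $k$ even,}\\p&\text{for $k$ odd,}\end{cases}
\]
with $\partial$ primitive. A {\bf $\Gamma$-algebra} is a dg algebra with a
closed derivation $\partial$ of degree $k-1$ such that $\partial^\ell=0$. Up
to quasi-isomorphism these are the associative algebras in the derived
$\infty$-category $D(\Gamma)$ \cite[Theorem~4.1.8.4]{lur17}. Hochschild
complexes, and $\Hom$ and $\otimes$ of equivariant modules, are objects of
$D(\Gamma)$.

Put $V^\Gamma=\Hom_\Gamma(\F,V)$, and let $R=\F^\Gamma$, an
$E_\infty$-algebra. For $k$ even, $H^*R=\F[y]$ with $|y|=2-k$. For $k$ odd,
$H^*R=\F[y]\otimes\Lambda[t]$ with $|y|=2-p(k-1)$ and $|t|=2-k$. In both
cases $R$ is connective and $|y|$ is even and negative. The functor
$V\mapsto V^\Gamma$ has the monoidal left adjoint $-\otimes_R\F$. Since
$\Gamma$ is a finite extension of shifts of $\F$, we have
$V^\Gamma\otimes_R\F\simeq V$, and complexes with finite-dimensional
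cohomology correspond to perfect $R$-modules.

The two ingredients of the proof are the following.

\begin{prop}
\label{prop:exist}
For all large $p$, the model $E$ can be chosen to be a $\Gamma$-algebra with
$\partial e=0$, such that the class of $\partial$ is a non-zero multiple of
$\CO(a)$.
\end{prop}

This makes $B$ and $\WW$ into $\Gamma$-algebras.

\begin{prop}
\label{prop:extend}
The model $E_0$ can be chosen to be a $\Gamma$-algebra with
$\partial e_0=0$ and $e_0E_0e_0\simeq B$ as $\Gamma$-algebras, such that $y$
is nilpotent in $H^*\big(CC^*(\WW_0)^\Gamma\big)$.
\end{prop}

We first deduce the theorem, and prove the propositions afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{subsec:sh} it remains to show $\chi(W)=\chi(Q)$ in the main
case. The maps in Lemma~\ref{lem:dual}(c) are natural, hence equivariant.
Say $y^m=0$ in $H^*(CC^*(\WW_0)^\Gamma)$. By the triangle
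\[
CC^*(E_0,\Phi_0)\lra CC^*(E_0)\lra CC^*(\WW_0)
\]
the class $y^m$ lifts to $CC^*(E_0,\Phi_0)^\Gamma$. So the class
$y^m\in H^*(CC^*(B)^\Gamma)$ lifts to $(B^!\otimes_{B^e}B)^\Gamma$. This
statement only involves the $\Gamma$-algebra $B$. Reading it for $W$, we
obtain $\beta\in H^*(CC^*(E)^\Gamma)$ which maps to zero in
$CC^*(\WW)^\Gamma$ and restricts to $y^m$ on $B$.

The difference $y^m-\beta$ comes from $H^{m|y|}(J^\Gamma)$. The cone of $y$
on $J^\Gamma$ is $J$ for $k$ even, and an extension of $J$ and $J[k-2]$ for
$k$ odd. By Lemma~\ref{lem:dual}(b) it has no cohomology in degrees
$\leq0$. So every class of degree $\leq0$ in $J^\Gamma$ is divisible by $y$.
Dividing $m+1$ times, we get
\[
\beta=y^m(1-y\gamma)\,,\qquad\gamma\in H^{-|y|}\big(CC^*(E)^\Gamma\big)\,.
\]
As $E$ is smooth and proper, $CC^*(E)^\Gamma$ is a perfect $R$-module, so
its cohomology is bounded above. The class $\gamma$ has positive degree and
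is therefore nilpotent. Thus $1-y\gamma$ is a unit, and $y^m=0$ in
$H^*(CC^*(\WW)^\Gamma)$ as well.

Hochschild chains are a module over Hochschild cochains. So $y^m$ kills the
cohomology of $CC_*(\WW)^\Gamma$ and of $CC_*(\WW_0)^\Gamma$. By
\eqref{eq:triangle},
\[
CC_*(E)^\Gamma[y^{-1}]\simeq CC_*(B)^\Gamma[y^{-1}]\simeq
CC_*(E_0)^\Gamma[y^{-1}]\,.
\]
Clearing denominators gives a map of even degree between the perfect
$R$-modules $CC_*(E)^\Gamma$ and $CC_*(E_0)^\Gamma$ whose cone is
$y$-torsion. This cone has finite-dimensional cohomology, so it is a finite
extension of shifts of $\F$. Now $\F\otimes_R\F$ is a shift of $\Gamma$,
whose Euler characteristic is $0$ or $p$. Applying $-\otimes_R\F$ yields
$\chi(E)\equiv\chi(E_0)\bmod p$. By Lemma~\ref{lem:count},
$\chi(W)\equiv\chi(Q)\bmod p$. This holds for all large $p$.
\end{proof}


\subsection{Induced modules\label{subsec:induced}}

For a cofibrant module $X$ over a $\Gamma$-algebra $S$ let
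$X^\sharp=X\otimes_S(S\rtimes\Gamma)$ be the induced equivariant module.
Suppose $X$ has a connection $\nabla$. With Koszul signs understood,
$\delta=\nabla\otimes1-1\otimes\partial$ is a well defined closed
equivariant endomorphism of $X^\sharp$. The operator $\nabla^\ell$ is
$S$-linear, and
\begin{equation}
\label{eq:delta}
[\delta,f]=[\nabla,f]\quad\text{for }f\in\End_S(X)\,,\qquad
\delta^\ell=\nabla^\ell\,.
\end{equation}
As an $S$-module, $X^\sharp=\bigoplus_{j<\ell}\delta^jX$ is a sum of shifts
of $X$. If $X$ is itself equivariant, then $X^\sharp\simeq X\otimes\Gamma$.


\subsection{Constructing the action\label{subsec:exist}}

We prove Proposition~\ref{prop:exist}. The directed $A_\infty$-category of
the thimbles and the cocycle $\CO(a)$ on it are defined over $\Z$. We fix
them before choosing $p$.

Let $k$ be odd. The cobar construction on the bar construction of this
category is a finite-dimensional dg algebra, whose range of degrees does not
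depend on $p$. The cocycle induces a closed derivation $\partial$ of degree
$k-1$ on it. For large $p$ we have $\partial^p=0$ for degree reasons.

Let $k$ be even. A multiple of $a$ is dual to a smooth cycle $Z$ that misses
the thimbles. Counting polygons with $j$ interior marked points on $Z$, with
weight $t^j/j!$, gives the bulk deformation over $\Q[t]$, $|t|=2-k$. This
construction of Fukaya--Oh--Ohta--Ono is carried out for exact Lagrangians
and cycles of even codimension $k>2$ in \cite{sie16}. It applies unchanged
to the thimbles, since the polygons stay in a compact set \cite{gps20}. The
linear term is the cocycle $\CO([Z])$. Only finitely many structure
constants are non-zero, so we can reduce modulo a large prime. Let $E_t$ be
a dg model that is free over $\F[t]$. Adjoin an odd central variable $\eta$
with $d\eta=t$. Then $E_t[\eta]\simeq E_t/t$ is a $\Gamma$-algebra for
$\partial=\partial/\partial\eta$, and the class of $\partial$ is the linear
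term of the deformation, up to sign.

In both cases we have a $\Gamma$-algebra $E'$ with $\XX=\Perf E'$. The class
$\CO(a)$ vanishes on $G$, so $G^\sharp$ is a sum of shifts of $G$. We take
$E=\End_{E'}(E'\oplus G^\sharp)$ and let $e$ be the projection to
$G^\sharp$. \qed


\subsection{The category at infinity\label{subsec:infinity}}

The rest of this section proves Proposition~\ref{prop:extend}. For the
moment we ignore the action. Let $\rho(X)=Xe_0$ be the restriction from
$\XX_0$ to $B$-modules. Let $\YY$ be the thick subcategory generated by $B$
and $N=\rho(F)$. Put $\RR=\YY/\DD$, and let $P$ be the image of $N$ in
$\RR$. The functor $\rho$ descends to $\Perf A=\XX_0/\DD\ra\RR$.

\begin{lem}
\label{lem:gap}
The cone of $A\ra\End_\RR(P)$ is $A^\vee[1-n]$. In particular
\begin{equation}
\label{eq:gap}
A=\tau^{\leq0}\End_\RR(P)\,,\qquad
H^j\End_\RR(P)=0\quad\text{for }1\leq j\leq n-2\,.
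\end{equation}
Moreover, $\XX_0\simeq\YY\times_\RR\Perf A$.
\end{lem}

\begin{proof}
We have $\Hom_\YY(\rho X,\rho X')=\Hom_{E_0}(X\otimes_{E_0}\Phi_0,X')$. By
Lemma~\ref{lem:dual}(a) the cone of $\rho$ on $\Hom(X,X')$ is
$\Hom_{\WW_0}(X',X)^\vee[1-n]$. So $\rho$ preserves morphisms to and from
$\DD$. Morphisms in a quotient by $\DD$ are given by the cone of
\[
\Hom(G,X')\otimes_B\Hom(X,G)\lra\Hom(X,X')\,,
\]
and $\rho$ does not change the first term. Hence the square of morphism
complexes in $\XX_0$, $\YY$, $\Perf A$ and $\RR$ is cartesian. This gives
the first claim, and shows that $\XX_0$ embeds fully faithfully in the fibre
product.

Let $(Y,Z,\phi)$ be an object of the fibre product. After adding its shift
we may assume that $Z$ is the image of some $X\in\XX_0$. The isomorphism
$\phi$ is a roof between $\rho X$ and $Y$ whose legs have cones in $\DD$.
Since $\rho$ preserves morphisms to and from $\DD$, the roof lifts to
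$\XX_0$. So the object comes from $\XX_0$.
\end{proof}


\subsection{Lifting the cotangent fibre\label{subsec:lift}}

By Lemma~\ref{lem:neck}, after rescaling, the class of the derivation of $B$
is the restriction of $\CO(a)\in HH^k(E_0)$. The constructions of
Section~\ref{subsec:infinity} can be made for algebras with a derivation,
and then depend only on its Hochschild class. So $N$ has a connection, and
$A\ra\End_\RR(P)$ intertwines the induced derivations on cohomology. These
do not depend on the connection, by \eqref{eq:gap} and $k\leq n-2$.
Lemma~\ref{lem:x} gives
\[
x\in H^{1-k}\End_\RR(P)\,,\qquad\partial x=1\,.
\]

Form the $\Gamma$-algebra $C=\End_B(B\oplus N^\sharp)$, and its quotient $S$
by the projection to $B$. Then $\YY=\Perf C$ and $\RR=\Perf S$. Induction
commutes with equivariant functors, so $S\simeq P^\sharp$ as an equivariant
$S$-module.

We claim that $P$ has an equivariant lift. Choose a connection $\nabla$ on
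$P$, and let $\varepsilon\in H^{\ell(k-1)}\End_\RR(P)$ be the class of
$\nabla^\ell$. As $\partial\varepsilon=0$,
\[
(\ell-1)!\,\varepsilon=\partial^{\ell-1}\big(x^{\ell-1}\varepsilon\big)\,.
\]
But $x^{\ell-1}\varepsilon$ has degree $k-1$ and vanishes by \eqref{eq:gap}.
So $\varepsilon=0$. By \eqref{eq:delta}, the equivariant endomorphisms $x$
and $\delta$ of $P^\sharp$ satisfy $[\delta,x]=1$ and $\delta^\ell=0$ in
cohomology. It follows that
\[
\pi=\frac{1}{(\ell-1)!}\,\delta^{\ell-1}x^{\ell-1}
\]
satisfies $\pi\delta^{\ell-1}=\delta^{\ell-1}$, and is an idempotent. On the
underlying module $\bigoplus_j\delta^jP$ it factors through the last summand
and is the identity there. So a shift $\tilde P$ of its image is an
equivariant module with underlying module $P$. Putting
$S_1=\End_S(\tilde P)$, we obtain an equivalence of $\Gamma$-algebras
\begin{equation}
\label{eq:matrix}
S\simeq\End_S(\tilde P\otimes\Gamma)\simeq S_1\otimes\End_\F(\Gamma)\,.
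\end{equation}


\subsection{Truncation\label{subsec:trunc}}

If $v\in H^*S_1$ and $\partial v=0$, then
$(\ell-1)!\,v=\partial^{\ell-1}(x^{\ell-1}v)$. Thus
$\ker\partial=\mathrm{im}\,\partial^{\ell-1}$, which means that $H^*S_1$ is
a free $\Gamma$-module. So in $D(\Gamma)$ the complex $S_1$ is a sum of
shifts of $\Gamma$, finitely many in each degree. By \eqref{eq:gap} each
summand lies entirely in degrees $\leq0$ or entirely in degrees $\geq n-1$.
The invariants of a summand are one copy of $\F$, in its top degree. Define
\[
\tilde A=\tau^{\leq0}\big(S_1^\Gamma\big)\,,\qquad
A_1=\tilde A\otimes_R\F\,.
\]
As $R$ is connective, $\tilde A$ is an $R$-algebra. We obtain a map of
$\Gamma$-algebras $A_1\ra S_1$ that picks out the summands in degrees
$\leq0$. The underlying map is therefore $A\ra\End_\RR(P)$. The class $y$
acts as zero on the cohomology of $A_1^\Gamma\simeq\tilde A$.

The algebra $\tilde A^e=\tilde A\otimes_R\tilde A^{\mathrm{op}}$ is
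connective with $H^0=\F$. So its connective module $\tilde A$ has a minimal
cell structure, with one cell for each basis element of the cohomology of
\[
\tilde A\otimes_{\tilde A^e}\F\simeq A\otimes_{A^e}\F\simeq C_{-*}(Q;\F)\,.
\]
There are finitely many cells. Hence $A_1$ is built equivariantly from
finitely many shifts of the bimodule $A_1^e$. It follows that
$CC^*(A_1)^\Gamma$ is a finite extension of shifts of $A_1^\Gamma$, and that
$y$ is nilpotent in its cohomology.


\subsection{Gluing back\label{subsec:glue}}

Using \eqref{eq:matrix} we define the $\Gamma$-algebra
\[
E_0=C\times_S\big(A_1\otimes\End_\F(\Gamma)\big)
\]
with the idempotent $e_0$ given by the projection to $B$. Then
$e_0E_0e_0\simeq B$. Without the action, $E_0$ is the endomorphism algebra
of $G^\sharp\oplus X$ in $\YY\times_\RR\Perf A\simeq\XX_0$, where $X$ has
the components $N^\sharp$ and $A\otimes\Gamma$. The image of $X$ generates
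$\XX_0/\DD$, so $E_0$ is a model for $\XX_0$. The induced equivariant map
$\WW_0\ra A_1\otimes\End_\F(\Gamma)$ is a quasi-isomorphism. Therefore
$CC^*(\WW_0)\simeq CC^*(A_1)$ in $D(\Gamma)$, and
Proposition~\ref{prop:extend} follows from Section~\ref{subsec:trunc}. \qed


\section{Homology spheres\label{sec:spheres}}

For homology spheres the gap \eqref{eq:gap} is too short for the preceding
argument. Instead we use that $A$ has a large centre.

\begin{prop}
\label{prop:spheres}
Let $Q$ be spin and an $\F_p$-homology sphere, with $p$ odd if $n$ is even.
Then $H^{n-1}(W;\F_p)=0$ and $\dim H^n(W;\F_p)=1$. In particular
$\chi(W)=\chi(Q)$.
\end{prop}

A rational homology sphere satisfies the hypothesis on its homology for all
large $p$. So this supplies what Lemma~\ref{lem:top} still requires. Write
$HH^j=HH^j(\WW)$. By (F4) and \eqref{eq:shplus}, $HH^j\cong H^j(W;\F)$ for
$j\geq n-1$.


\subsection{Tate cohomology\label{subsec:tate}}

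Let $\TT$ be the cone of $B^!\otimes_{B^e}B\ra CC^*(B)$. It is the
endomorphism algebra of the diagonal in $D(B^e)/\Perf B^e$, and depends only
on $\DD$. Likewise $CC^*(\WW)$ is the endomorphism algebra of $E$ in
$\Perf E^e/\Perf B^e$. So restriction gives a map of algebras
$CC^*(\WW)\ra\TT$. By Lemma~\ref{lem:dual} it sits in an exact triangle
\begin{equation}
\label{eq:tate}
J\lra CC^*(\WW)\lra\TT\,.
\end{equation}
Hence $HH^j\ra H^j\TT$ is bijective for $j\leq n-2$ and injective for
$j=n-1$.

We compute $H^*\TT$ from $W_0$. The algebra $A$ is free on one generator $x$
of degree $1-n$. Let $u\in HH^*(A)$ be the central element $x$ for $n$ odd,
and $x^2$ for $n$ even. The cone of $u$ is a finite-dimensional
$\WW_0$-bimodule. It is perfect over $E_0^e$ and restricts to zero on $B$.
So $u$ is invertible in $H^*\TT$. As $J_0$ is bounded below, it is
$u$-torsion. With $b=x\,\partial/\partial x$, of degree $1$, we get
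\[
H^*\TT=HH^*(A)[u^{-1}]=\F[u^{\pm1}]\oplus\F[u^{\pm1}]\,b\,.
\]
In particular $u$ lifts to $HH^*(\WW)$, and $\dim HH^1=1$.

A class in $HH^n(E)$ vanishes on the thimbles, because they are exceptional.
If it also vanishes on $G$, it is represented by a derivation $\partial$ of
degree $n-1$ with $\partial e=0$. This derivation acts on \eqref{eq:tate},
compatibly with products.


\subsection{Odd dimensions\label{subsec:odd}}

A non-zero class in $HH^{n-1}$ would map to a non-zero multiple of $u^{-1}$,
but its square lies in $HH^{2n-2}=0$. So $HH^{n-1}=0$. As $u^{-1}$ does not
lift, $(HH^n)^\vee=H^nJ\neq0$.

Let $a$ generate $H^n(Q;\Z)$. The restriction of $\CO(a)\in HH^n(E_0)$ to
$B$ lifts to $HH^n(E)$, because $H^{n+1}J=(HH^{n-1})^\vee=0$. Let $\partial$
represent a lift. By Lemma~\ref{lem:x} we have $\partial u=1$ in $H^0\TT$
after rescaling, and hence in $HH^0$. For $c\in HH^n$ we have
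$\partial c\in HH^{2n-1}=0$, so
\[
c=\partial(uc)\in\partial\big(HH^1\big)\,.
\]
Thus $\dim HH^n=1$.


\subsection{Even dimensions\label{subsec:even}}

By Lemma~\ref{lem:top} and \eqref{eq:pair}, $HH^{n-1}=0$ and $HH^n\neq0$.
Since $H^{n-1}\TT=H^n\TT=0$, we have $H^nJ\cong HH^n$. So a non-zero class
$c\in HH^n$ lifts to a class in $HH^n(E)$ that vanishes on $\DD$. Let
$\partial$ represent this lift.

We claim that $\partial\colon H^nJ\ra H^{2n-1}J$ is non-zero. The
isomorphism \eqref{eq:serre} commutes with $\partial$ up to a class in
$HH^{n-1}=0$. So this map is dual to the Lie derivative
$L_c\colon HH_{n-1}(\WW)\ra HH_0(\WW)$. By Cartan's formula and
$HH_{-1}(\WW)=0$ we have $L_c=\pm\iota_c\Delta$, where $\Delta$ is Connes'
operator. By (F4) the contraction $\iota_c$ is injective on the line
$HH_n(\WW)$. Under (F4), $\Delta$ is the BV operator \cite{gan23}. It is
non-zero on $x\in HH_{n-1}(A)$, which says that $W_0$ has a dilation. By
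\cite[Corollary~H]{zhou21} so does $W$. Hence $\Delta$ is non-zero on
$HH_{n-1}(\WW)$, and the claim follows.

For a complex $V$ on which $\partial$ acts, let $V^\partial$ be the fibre of
$\partial$, and let $t$ generate $H^{2-n}(\F^\partial)$. There are exact
sequences
\[
H^{j-1}V\xrightarrow{\ \partial\ }H^{j+n-2}V\xrightarrow{\ t\ }
H^j(V^\partial)\lra H^jV\xrightarrow{\ \partial\ }H^{j+n-1}V\,.
\]
Put $K=CC^*(\WW)^\partial$. For degree reasons $u$ lifts to $K$, and
\[
H^nK=HH^n\,,\qquad H^{2n}K=0\,,\qquad H^{2-n}K=\F t\,.
\]
By the claim some $c'\in H^nK$ does not come from $J^\partial$. So $c'$ maps
to a non-zero element $\lambda tu^{-1}$ of
$H^n(\TT^\partial)=t\,H^{2n-2}\TT$. It follows that $uc'=\lambda t$ in
$H^*K$. For any $c''\in HH^n$ we obtain
\[
\lambda tc''=u(c'c'')=0\,.
\]
By the exact sequence this means $c''\in\partial(HH^1)$. Thus
$\dim HH^n=1$. This proves Proposition~\ref{prop:spheres}, and completes the
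proof of Theorem~\ref{thm:main}. \qed


\begin{thebibliography}{99}

\bibitem{abo11} M. Abouzaid,
A cotangent fibre generates the Fukaya category,
\emph{Adv. Math.} {\bf 228} (2011), 894--939.

\bibitem{abo15} M. Abouzaid,
Symplectic cohomology and Viterbo's theorem, arXiv:1312.3354.

\bibitem{afo17} P. Albers, U. Frauenfelder, A. Oancea,
Local systems on the free loop space and finiteness of the Hofer--Zehnder
capacity, \emph{Math. Ann.} {\bf 367} (2017).

\bibitem{bdho24} J.-F. Barraud, M. Damian, V. Humili\`ere, A. Oancea,
Floer homology with DG coefficients. Applications to cotangent bundles,
arXiv:2404.07953.

\bibitem{bgz19} K. Barth, H. Geiges, K. Zehmisch,
The diffeomorphism type of symplectic fillings,
\emph{J. Symplectic Geom.} {\bf 17} (2019), 929--971.

\bibitem{bsz25} J. Bimmermann, B. Stratmann, K. Zehmisch,
Fitting without fittings, arXiv preprint, June 2025.

\bibitem{behwz03} F. Bourgeois, Ya. Eliashberg, H. Hofer, K. Wysocki,
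E. Zehnder, Compactness results in symplectic field theory,
\emph{Geom. Topol.} {\bf 7} (2003).

\bibitem{bgm22} J. Bowden, F. Gironella, A. Moreno,
Bourgeois contact structures: tightness, fillability and applications,
\emph{Invent. Math.} {\bf 230} (2022).

\bibitem{buch21} R.-O. Buchweitz,
\emph{Maximal Cohen--Macaulay modules and Tate cohomology},
Amer. Math. Soc. (2021).

\bibitem{cdgg24} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini,
R. Golovko, Geometric generation of the wrapped Fukaya category of Weinstein
manifolds and sectors,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 57} (2024).

\bibitem{co18} K. Cieliebak, A. Oancea,
Symplectic homology and the Eilenberg--Steenrod axioms,
\emph{Algebr. Geom. Topol.} {\bf 18} (2018).

\bibitem{gan13} S. Ganatra,
Symplectic cohomology and duality for the wrapped Fukaya category,
arXiv:1304.7312.

\bibitem{gan23} S. Ganatra,
Cyclic homology, $S^1$-equivariant Floer cohomology and Calabi--Yau
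structures, \emph{Geom. Topol.} {\bf 27} (2023).

\bibitem{ggv22} S. Ganatra, Y. Gao, S. Venkatesh,
Rabinowitz Fukaya categories and the categorical formal punctured
neighborhood of infinity, arXiv:2212.14863.

\bibitem{gps20} S. Ganatra, J. Pardon, V. Shende,
Covariantly functorial wrapped Floer theory on Liouville sectors,
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 131} (2020).

\bibitem{gps24} S. Ganatra, J. Pardon, V. Shende,
Sectorial descent for wrapped Fukaya categories,
\emph{J. Amer. Math. Soc.} {\bf 37} (2024).

\bibitem{gkz23} H. Geiges, M. Kwon, K. Zehmisch,
Diffeomorphism type of symplectic fillings of unit cotangent bundles,
\emph{J. Topol. Anal.} {\bf 15} (2023).

\bibitem{gp17} E. Giroux, J. Pardon,
Existence of Lefschetz fibrations on Stein and Weinstein domains,
\emph{Geom. Topol.} {\bf 21} (2017).

\bibitem{kuz08} A. Kuznetsov,
Lefschetz decompositions and categorical resolutions of singularities,
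\emph{Selecta Math.} {\bf 13} (2008).

\bibitem{ko26} M. Kwon, T. Oba,
Symplectic fillings of unit cotangent bundles of spheres and applications,
\emph{Adv. Math.} {\bf 486} (2026), 110748.

\bibitem{kz19} M. Kwon, K. Zehmisch,
Fillings and fittings of unit cotangent bundles of odd-dimensional spheres,
\emph{Q. J. Math.} {\bf 70} (2019).

\bibitem{lur17} J. Lurie, \emph{Higher algebra} (2017).

\bibitem{mcd91} D. McDuff,
Symplectic manifolds with contact type boundaries,
\emph{Invent. Math.} {\bf 103} (1991).

\bibitem{qi14} Y. Qi, Hopfological algebra,
\emph{Compos. Math.} {\bf 150} (2014).

\bibitem{rit09} A. Ritter,
Novikov-symplectic cohomology and exact Lagrangian embeddings,
\emph{Geom. Topol.} {\bf 13} (2009).

\bibitem{sei08} P. Seidel,
\emph{Fukaya categories and Picard--Lefschetz theory},
Eur. Math. Soc. (2008).

\bibitem{sie16} K. Siegel,
Squared Dehn twists and deformed symplectic invariants, arXiv:1609.08545.

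\bibitem{syl19} Z. Sylvan,
Orlov and Viterbo functors in partially wrapped Fukaya categories,
arXiv:1908.02317.

\bibitem{zhou21} Z. Zhou,
Symplectic fillings of asymptotically dynamically convex manifolds I,
\emph{J. Topol.} {\bf 14} (2021); arXiv:1907.09510.

\bibitem{zhou26} Z. Zhou,
Symplectic $\mathbb{CP}^n$ recognition and filling rigidity via Rabinowitz
Floer homology, arXiv:2611.23833.

\end{thebibliography}

\end{document}
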